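\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\O}{{\mathcal O}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Y}{{\mathcal Y}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Supp}{Supp}
\def\geq{\geqslant}
\def\leq{\leqslant}

\begin{document}

\title[Threefold sections of negative Kodaira dimension]{On varieties whose general threefold section has negative Kodaira dimension}
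\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a complex projective variety of dimension $n\geq 4$, with arbitrary singularities, whose general threefold section has negative Kodaira dimension. We prove that either $\deg V\leq 1764$, or $V$ is fibred in linear spaces, in varieties of degree at most $4$ with rational curve sections, or in varieties of degree at most $36$ with rational surface sections. The bound is sharp, and we find the extremal varieties. For sections of any dimension we obtain the same kind of statement, with a bound which is an explicit function of the gaps of log canonical thresholds. It is sharp whenever these gaps have their expected values. The main tool is an inequality between the degree of an ample Weil divisor and the slopes of its Atiyah sheaf.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with irreducible complex projective varieties $V\subseteq\p^r$ of dimension $n$ whose general linear section of some dimension $k<n$ has negative Kodaira dimension. No assumption is made on the singularities of $V$.

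The case $k=1$ is classical: a surface with rational hyperplane sections is ruled by lines or has degree at most $4$, and the extremal example is the Veronese surface. Castelnuovo \cite[pp.~187--188]{Ca} asked for the corresponding statement about linear systems of rational surfaces. The case $k=2$ was studied by Fano \cite{Fa} and Morin \cite{Mo}, and with Mori theory by Campana--Flenner \cite{CF} and Mella \cite{Me}. Morin's list of threefolds was finally established by Ciliberto and Fontanari \cite{CiFo}. Apart from the threefolds fibred in lines, planes, quadrics or Veronese surfaces, the largest degree on the list is $36$. It is attained by $\p(1,1,2,3)$, mapped to $\p^{22}$ by the forms of degree $6$.

The proof in \cite{CiFo} goes through the del Pezzo surfaces one by one. For $k=3$ their place is taken by the terminal Fano threefolds, which are not classified. Birkar's theorem \cite{Bi} implies that the varieties which are not fibred have bounded degree (compare \cite{HJ}), but gives no value for the bound. Our main result determines it.

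\begin{theorem}\label{thm:main1}
Let $V\subseteq\p^r$ be an irreducible projective variety of dimension $n\geq 4$ whose general threefold section $W$ has negative Kodaira dimension. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] $V$ is fibred in linear spaces of dimension $n-3$ over a threefold birational to $W$;
\item[(ii)] $V$ is fibred over a surface in varieties of degree at most $4$ with rational curve sections;
\item[(iii)] $V$ is fibred over a curve in varieties of degree at most $36$ with rational surface sections;
\item[(iv)] $W$ is rationally connected and $\deg V\leq 1764$.
\end{enumerate}
For every $n\geq4$ there are such varieties of degree $1764$ which satisfy none of {\rm(i)--(iii)}. The normalization of any of them is $\p(1,1,6,14,21)$, polarized by $\O(42)$, or a cone over it.
\end{theorem}

Fibrations are understood to be rational maps. For $n=4$ the fibres in (iii) are among the threefolds classified in \cite{CiFo}. In the language of Castelnuovo's question the theorem gives the following.

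\begin{corollary}
Consider a linear system without fixed components of rational, or just uniruled, hypersurfaces in $\p^4$, which maps $\p^4$ birationally to its image. Suppose that four general members meet in more than $1764$ points off the base locus. Then $\p^4$ has a fibration whose general fibre is cut by a general member, off the base locus, in one point, in a rational curve, or in a rational surface.
\end{corollary}

The numbers $4,36,1764$ come from the Sylvester sequence
$$
s_1=2,\quad s_2=3,\quad s_3=7,\quad s_4=43,\quad\dots,\qquad s_{d+1}=s_1\cdots s_d+1,
$$
and they enter through log canonical thresholds. Let $\T_d$ be the set of log canonical thresholds of non-zero functions vanishing at the origin of a $d$-dimensional klt germ. We call
$$
0=t_0<t_1<\dots<t_k<1
$$
a \emph{gap sequence} if $\T_d\cap(t_d,1)=\emptyset$ for $1\leq d\leq k$. Gap sequences exist for all $k$ by \cite{HMX}. Following Koll\'ar (see \cite[\S5]{Ko94}, \cite[\S8]{Ko97}), one expects that
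\begin{equation}\label{eq:syl}
t_d=\frac1{s_1}+\dots+\frac1{s_d}=1-\frac1{s_{d+1}-1},
\end{equation}
the threshold of $x_1^{s_1}+\dots+x_d^{s_d}$, defines a gap sequence. This is known for $k\leq3$. That is,
\begin{equation}\label{eq:kollar}
\T_1\cap(\tfrac12,1)=\T_2\cap(\tfrac56,1)=\T_3\cap(\tfrac{41}{42},1)=\emptyset,
\end{equation}
by \cite[\S5]{Ko94} (see also the introduction of \cite{Pr}). We prove the following in all dimensions.

\begin{theorem}\label{thm:main2}
Let $V\subseteq\p^r$ be an irreducible projective variety of dimension $n>k\geq1$ whose general $k$-dimensional linear section has negative Kodaira dimension. Let $t_0,\dots,t_k$ be a gap sequence. Then there are an integer $0\leq e\leq k$ and a fibration $V\dashrightarrow B$, with $\dim B=k-e$, whose general fibre $F$ has rationally connected general $e$-dimensional section and satisfies
$$
\deg F\leq\frac1{(t_1-t_0)(t_2-t_1)\cdots(t_e-t_{e-1})(1-t_e)}.
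$$
For the values \eqref{eq:syl} the right hand side is $(s_{e+1}-1)^2$.
\end{theorem}

\begin{theorem}\label{thm:main3}
Let $n>k\geq2$ and $u=s_{k+1}-1$, and put
$$
\p_{n,k}=\p\Big(1,1,\frac u{s_k},\dots,\frac u{s_1},\underbrace{u,\dots,u}_{n-k-1}\Big).
$$
\begin{enumerate}
\item[(a)] The image of $\p_{n,k}$ under $|\O(u)|$ has degree $u^2$ and satisfies the hypothesis of Theorem \ref{thm:main2}. It has no fibration as in that theorem with $\dim B>0$.
\item[(b)] Suppose that \eqref{eq:syl}, for $d\leq k$, is a gap sequence. Then every $n$-dimensional variety with the properties in {\rm(a)} has normalization $\p_{n,k}$, polarized by $\O(u)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main1} is the case $k=3$ of these two theorems, by \eqref{eq:kollar}. For $k=2$ they give Morin's bound $36$, for every $n$ and without any classification.

Let us say what is not proved here. For $k\geq4$ the sharp value $(s_{k+1}-1)^2$ is conditional on the expected gaps. We do not list the varieties in case (iv), and we do not determine the largest dimension of their linear span; for $n=4$ the extremal variety spans a $\p^{351}$. Its general hyperplane section is irrational by \cite{ChP}, so the best bound for \emph{rational} threefold sections also remains open.

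The idea is to treat a Fano variety of Picard number one as if it were a weighted projective space. Its weights are the Harder--Narasimhan slopes of an Atiyah sheaf, and its degree is at most the inverse of their product (Theorem \ref{thm:weights}). Partial sums of the weights are bounded by degrees of foliations, and these are bounded by log canonical thresholds (Proposition \ref{prop:leaf}). Bounding the degree of a Fano variety through the slopes of sheaves of differential operators goes back to Ran and Clemens \cite{RC}; see \cite{BY} for a recent use of slopes on Gorenstein Fano fourfolds. The facts we need on leaves are due to Bogomolov--McQuillan \cite{BM} and Araujo--Druel \cite{AD1,AD2}. The final numerical step is modelled on arguments for Egyptian fractions \cite{So} and lattice simplices \cite{AKN}. The alternative between a fibration and a bound has a counterpart for lattice polytopes in \cite{NZ}.

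In \S\ref{sec:basic} we fix notation and pass to a Mori fibre space. Weights are studied in \S\ref{sec:weights} and leaves in \S\ref{sec:leaves}. Theorems \ref{thm:main2} and \ref{thm:main3} are proved in \S\ref{sec:proof2} and \S\ref{sec:proof3}.

\section{Basic definitions}\label{sec:basic}

We use the terminology of \cite{KM,Ko13} for pairs. Two results of \cite{BCHM} will be used freely. First, if $X$ is smooth and projective, $L$ is nef and big, and $K_X+L$ is pseudoeffective, then a multiple of $K_X+L$ is effective. Second, if the log canonical divisor of a projective $\Q$-factorial dlt pair is not pseudoeffective over a base, then a minimal model program over that base ends with a $\Q$-factorial dlt Mori fibre space.

Let $V$, $n$, $k$ be as in Theorem \ref{thm:main2} and put
$$
c=n-k.
$$
On any smooth projective variety mapping to $V$ we write $L$ for the pull-back of the hyperplane class. A \emph{fibration} of $V$ is a dominant rational map $f:V\dashrightarrow B$ whose general fibre is irreducible of positive dimension. We allow $B$ to be a point. We say that $f$ is \emph{negative} if $K_{\widetilde F}+cL$ is not pseudoeffective on a resolution $\widetilde F$ of the closure of a very general fibre. Equivalently, no positive multiple of $K+cL$ has a section on the generic fibre of a resolution of $f$.

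The constant map is negative. Otherwise a multiple of $K_X+cL$ would be effective on a resolution $X$ of $V$. By adjunction the intersection of $c$ general hyperplane sections would then have a non-zero plurigenus. Hence we can choose a negative fibration whose fibres have the smallest possible dimension. We call it \emph{minimal}.

\begin{proposition}\label{prop:mori}
Let $f:V\dashrightarrow B$ be a minimal negative fibration, with fibres of dimension $m$. Then $f$ is birational to a Mori fibre space $\Y\to Z$, with $\Y$ $\Q$-factorial and klt, such that $M$ and $-(K_\Y+cM)$ are ample over $Z$, where $M$ is the birational transform of a general hyperplane section. Moreover $m\geq c$, and the section of a general fibre of $f$ by $c$ general hyperplanes is rationally connected. If $m=c$ it is a single point.
\end{proposition}

\begin{proof}
Take a resolution $X$ of $V$ on which $f$ is a morphism, with $B$ smooth and projective. Let $H_1,\dots,H_c$ be the pull-backs of general hyperplanes. A minimal model program for $(X,\sum H_i)$ over $B$ ends with a Mori fibre space $\Y\to Z$. We keep the names $H_i$ on $\Y$. The divisor $-(K_\Y+cM)$ is ample over $Z$, and so is $M$, because it is big. Thus $V\dashrightarrow Z$ is negative, and by minimality $Z\to B$ is birational.

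The program is an isomorphism at the generic point of each lc centre of $(\Y,\sum H_i)$. Therefore $H_1\cap\dots\cap H_i\subset\Y$, if non-empty, is irreducible and birational to the corresponding intersection on $X$. It is normal by \cite[Thm.~4.16]{Ko13}.

Let $G_0$ be a general fibre of $\Y\to Z$ and put $G_i=G_0\cap H_1\cap\dots\cap H_i$, which is normal. Suppose that $G_{i-1}$ is irreducible of positive dimension. By adjunction it carries a dlt log Fano structure, whose reduced boundary is cut out by the ample divisors $H_i,\dots,H_c$. If $\dim G_{i-1}\geq2$, then $G_i$ is connected, hence irreducible. If $G_{i-1}$ is a curve, its boundary has degree less than $2$, so $i=c$ and $G_c$ is one point. We conclude that $m\geq c$ and that $G_c$ is a point or a log Fano variety. So it is rationally connected by \cite{Zh}.
\end{proof}

\section{The weights of a polarized variety}\label{sec:weights}

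In this section $Y$ is a normal projective variety of dimension $m\geq1$ and $A$ is an ample $\Q$-Cartier Weil divisor on it. We define the degree of a sheaf by
$$
\deg\E=\frac{c_1(\E)\cdot A^{m-1}}{A^m},
$$
and we use the corresponding slopes. Subsets of codimension two play no role and are removed when convenient. Recall that tensor products and symmetric powers of semistable sheaves are semistable, and that Harder--Narasimhan filtrations commute with finite pull-backs \cite[Ch.~3]{HL}.

Let $U$ be the smooth locus of $Y$ and consider the $\mathbb G_m$-bundle
$$
P=\Spec_U\bigoplus_{i\in\Z}\O_U(iA)\longrightarrow U.
$$
Its ring of functions is the finitely generated graded ring $R=\bigoplus_{i\geq0}R_i$, where $R_i=H^0(Y,\O_Y(iA))$, and $P$ is open in $\Spec R$. Equivariant sheaves on $P$ descend to $U$. The tangent bundle of $P$ descends to the \emph{Atiyah sheaf} $\D$, which we extend to $Y$ as a reflexive sheaf. On $U$ there is an exact sequence
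\begin{equation}\label{eq:atiyah}
0\longrightarrow\O\longrightarrow\D\longrightarrow T_Y\longrightarrow0,
\end{equation}
whose splittings are the connections on $\O(A)$. A map $\O(\nu A)\to\D$ is the same thing as a derivation of $R$ of degree $-\nu$.

The \emph{weights} of $(Y,A)$ are the slopes
$$
\nu_1\geq\dots\geq\nu_{m+1}
$$
of the graded pieces of the Harder--Narasimhan filtration of $\D$, each repeated as many times as the rank. We write $\D^{>\nu}$ for the term of the filtration made of the pieces of slope larger than $\nu$. On a well formed weighted projective space with $A=\O(1)$ we recover the usual weights, and equality holds in the next theorem.

\begin{theorem}\label{thm:weights}
Suppose that all the weights of $(Y,A)$ are positive.
\begin{enumerate}
\item[(a)] One has $A^m\,\nu_1\cdots\nu_{m+1}\leq1$.
\item[(b)] Suppose that equality holds. Let $\partial:\O(\nu A)\to\D$ be a map whose image is not contained in $\D^{>\nu}$. Then there is an $x\in R_\nu$ with $\partial x=1$.
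\end{enumerate}
\end{theorem}

\begin{proof}
(a) For $\alpha\in\N^{m+1}$ put $w(\alpha)=\sum\nu_i\alpha_i$. Fix a positive integer $p$ and let
$$
\W=\bigoplus_{i\leq p}R_i\otimes\O_U(-iA).
$$
Its pull-back to $P$ is the trivial bundle with fibre $R_{\leq p}$. Taking Taylor expansions defines equivariant maps from this bundle to the jet bundles of $P$. Their kernels descend to a finite filtration $\W=\W_0\supseteq\W_1\supseteq\cdots$. At a general point of $P$ the fibre of $\W_\ell$ consists of the functions in $R_{\leq p}$ vanishing there to order at least $\ell$. Taking initial forms gives injections
$$
\W_\ell/\W_{\ell+1}\hookrightarrow S^\ell\D^\vee.
$$

The Harder--Narasimhan filtration of $S^\ell\D^\vee$ is induced by that of $\D$, and its associated graded sheaf is $S^\ell(\gr\D)^\vee$. The rank of the piece of slope $-w$ is the number of $\alpha$ with $|\alpha|=\ell$ and $w(\alpha)=w$. The induced filtration on $\W_\ell/\W_{\ell+1}$ has quotients $\W_{\ell,w}$, which are subsheaves of these semistable pieces. Hence
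$$
\deg\W_{\ell,w}\leq-w\cdot\operatorname{rk}\W_{\ell,w}.
$$
For each $(\ell,w)$ choose $\operatorname{rk}\W_{\ell,w}$ distinct vectors $\alpha$ with $|\alpha|=\ell$ and $w(\alpha)=w$. Let $\Sigma$ be the set of all chosen vectors. Adding ranks and degrees, we find
$$
|\Sigma|=\sum_{i\leq p}\dim R_i,\qquad\sum_{\alpha\in\Sigma}w(\alpha)\leq-\deg\W=\sum_{i\leq p}i\dim R_i.
$$
Therefore
\begin{equation}\label{eq:count}
\sum_{i\leq p}(p-i)\dim R_i\ \leq\ \sum_{\alpha\in\Sigma}\big(p-w(\alpha)\big)\ \leq\sum_{\alpha\in\N^{m+1}}\max\{p-w(\alpha),0\}.
\end{equation}
As $p\to\infty$, the first and the last sum are asymptotic to
$$
A^m\,\frac{p^{m+2}}{(m+2)!}\qquad\text{and}\qquad\frac1{\nu_1\cdots\nu_{m+1}}\,\frac{p^{m+2}}{(m+2)!}
$$
respectively. This proves (a).

(b) The image of $\partial$ lies in the part of $\D$ of slope at least $\nu$. So $\nu=\nu_j$ for some $j$, and $\partial$ induces a non-zero map $\gr\partial$ to the graded piece of slope $\nu$.

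Suppose that there is no $x$ as in the statement. If $g\in R_i$, with $i>0$, and $\partial^hg\neq0$, then $h\nu<i$. Indeed, if $h\nu=i$, a scalar multiple of $\partial^{h-1}g$ would serve as $x$. Apply this to finitely many homogeneous generators of $R$. By the Leibniz rule there is a $\delta\in(0,1)$, independent of $p$, such that $\partial^h$ kills $R_{\leq p}$ whenever $h\nu>(1-\delta)p$. Let $h$ be the least such integer.

If a function is killed by $\partial^h$, its initial form at a point is killed by the $h$-th power of the value of $\partial$ at that point. So $\W_\ell/\W_{\ell+1}$ is killed by $h$-fold contraction with $\partial$, and $\W_{\ell,w}$ is killed by $h$-fold contraction with $\gr\partial$. Choose a homogeneous basis of the generic fibre of $\gr\D$ whose $j$-th vector is given by $\gr\partial$. The kernel of the contraction is spanned by the monomials with $\alpha_j<h$. Thus $\Sigma$ can be chosen among the vectors with $\nu_j\alpha_j\leq(1-\delta)p$. Restricting the last sum in \eqref{eq:count} to these vectors, we get
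$$
A^m\,\nu_1\cdots\nu_{m+1}\leq1-\delta^{m+2},
$$
a contradiction.
\end{proof}

\section{Leaves and log canonical thresholds}\label{sec:leaves}

We fix a gap sequence $t_0,\dots,t_k$ and an integer $c\geq1$, and we set
$$
\theta_j=\begin{cases}j&\text{if }0\leq j\leq c-1,\\ c-1+t_{j-c+1}&\text{if }c-1\leq j\leq c-1+k.\end{cases}
$$
This sequence is increasing and all its terms are less than $c$.

\subsection{A cone construction}
The next lemma produces an element of $\T_d$ from a log Fano pair.

\begin{lemma}\label{lem:cone}
Let $G$ be a klt Fano variety of dimension $g$, with $1\leq g\leq b+k$. Let $D_0,\dots,D_b,H$ be effective Weil divisors, each $\Q$-linearly equivalent to a positive multiple of $-K_G$. Assume that each $D_i$ is a disjoint union of prime divisors, and put $D=\sum D_i$. Let $\lambda>0$ be a rational number such that $(G,D+\lambda H)$ is dlt and $-(K_G+D+\lambda H)$ is ample. Then $g>b$. If moreover $K_G+D+H$ is ample, then $\lambda\leq t_{g-b}$.
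\end{lemma}

\begin{proof}
Consider the affine cone over $G$ with respect to a Cartier multiple of $-K_G$. It is klt, and the cones over the $D_i$ and $H$ are $\Q$-Cartier. Taking index one covers at the vertex, we get a klt germ $(Z_0,o)$ of dimension $g+1$ on which they become Cartier divisors through $o$. We keep their names. By \cite[Lemma~3.1]{Ko13} and \cite[Prop.~5.20]{KM}, the pair $(Z_0,D+\lambda H)$ is lc. If $K_G+D+H$ is ample, then $(Z_0,D+H)$ is not lc at $o$.

The lc centres of $(Z_0,D_0+\dots+D_i)$ have codimension at most $i+1$. Indeed, $o$ is not one of them, since the pair stays lc after adding $\lambda H$. The others lie over cones over lc centres of the dlt pair $(G,D_0+\dots+D_i)$, and these are components of intersections of some of $D_0,\dots,D_i$.

For $1\leq i\leq b+1$ let $Z_i$ be the subscheme $D_0\cap\dots\cap D_{i-1}$ of $Z_0$. We claim that, for $0\leq i\leq b+1$:
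\begin{enumerate}
\item[(1)] $Z_i$ is a klt germ of dimension $g+1-i$;
\item[(2)] for an effective $\Q$-Cartier $\Q$-divisor $\Xi$ on $Z_0$, the pair $(Z_0,D_0+\dots+D_{i-1}+\Xi)$ is lc if and only if $Z_i\not\subseteq\Supp\Xi$ and $(Z_i,\Xi_{|Z_i})$ is lc.
\end{enumerate}
Note that (2), with $\Xi=\lambda H$, implies $\dim Z_i>0$.

The claim is clear for $i=0$. Assume it for some $i\leq b$. By (2), the pair $(Z_i,D_{i|Z_i})$ is lc. Suppose that it has an lc centre of codimension at least two. This centre has codimension at least $i+2$ in $Z_0$. So it lies on a Cartier divisor $N$ which contains no lc centre of $(Z_0,D_0+\dots+D_i)$. Then $\Xi=D_i+\varepsilon N$, with $\varepsilon>0$ small, contradicts (2). Hence $(Z_i,D_{i|Z_i})$ is plt, and $Z_{i+1}$ is normal. Being a normal Cartier divisor, it has zero different, so it is klt. Property (2) for $i+1$ follows from adjunction and its inversion \cite{Ka}. This proves the claim.

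In particular $g-b=\dim Z_{b+1}>0$. If $K_G+D+H$ is ample, (2) shows that the log canonical threshold of $H$ on $Z_{b+1}$ lies in $[\lambda,1)$. It belongs to $\T_{g-b}$, so $\lambda\leq t_{g-b}$.
\end{proof}

\subsection{The bound for a leaf}
The following proposition will be applied to the general leaf of a foliation.

\begin{proposition}\label{prop:leaf}
Let $F$ be a normal projective variety of dimension $j$, with $1\leq j\leq c-1+k$. Let $\Delta$ be an effective $\Q$-divisor such that $K_F+\Delta$ is $\Q$-Cartier and $(F,\Delta)$ is not klt. Let $\rho:\widetilde F\to F$ be a resolution, and let $L$ be a big and base point free divisor on $\widetilde F$ with $K_{\widetilde F}+cL$ pseudoeffective. Suppose that
$$
-\rho^*(K_F+\Delta)\equiv\sigma L+N,
$$
where $\sigma\in\Q$ and $N$ is an effective $\Q$-divisor. Then $\sigma\leq\theta_j$.
\end{proposition}

\begin{proof}
Put $b=\min\{j,c-1\}$, so that $\theta_j=b+t_{j-b}$. Suppose that $\sigma>\theta_j$, and choose a rational number $\lambda$ with
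$$
t_{j-b}<\lambda<1,\qquad b+\lambda<\sigma.
$$
We are free to blow up $\widetilde F$. Write $\rho^*(K_F+\Delta)=K_{\widetilde F}+\widetilde\Delta$. We may assume that $\widetilde\Delta$ has a component with coefficient at least $1$. Since $L$ is big, there is an effective $N'\sim_\Q(\sigma-b-\lambda)L$ containing that component. The divisor $\Gamma=\widetilde\Delta+N+N'$ has a coefficient larger than $1$ and satisfies
$$
K_{\widetilde F}+\Gamma+(b+\lambda)L\equiv0,\qquad\rho_*\Gamma\geq0.
$$
After a further blow-up we may assume that $\Gamma$ has simple normal crossing support.

Let $\Lambda$ be obtained from $\Gamma$ by replacing the negative coefficients by $0$ and those larger than $1$ by $1$. Then $\Gamma=\Lambda+\Gamma'-\Gamma''$, where $\Gamma'$ and $\Gamma''$ are effective without common components, $\Gamma'$ is non-zero and supported on $\lfloor\Lambda\rfloor$, and $\Gamma''$ is $\rho$-exceptional. Take general $H_1,\dots,H_b,H\in|L|$ and put
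$$
\Theta=\Lambda+H_1+\dots+H_b+\lambda H.
$$
The pair $(\widetilde F,\Theta)$ is dlt and $K_{\widetilde F}+\Theta\equiv\Gamma''-\Gamma'$.

We claim that $\Gamma''-\Gamma'$ is not pseudoeffective. Suppose it is, and let $A$ be ample on $F$. Intersecting with $(\rho^*A)^{j-1}$, we see that $\Gamma'$ is exceptional. For rational $\varepsilon>0$ the divisor $\Gamma''-\Gamma'+\varepsilon\rho^*A$ is big. So there is an effective $A_\varepsilon\sim_\Q\varepsilon A$ with $\Gamma''-\Gamma'+\rho^*A_\varepsilon\geq0$. The coefficients of $\rho^*A_\varepsilon$ tend to zero with $\varepsilon$, and we get $\Gamma'=0$, a contradiction.

Hence a minimal model program for $(\widetilde F,\Theta)$ ends with a Mori fibre space. We keep the names of the divisors, and we let $G$ be a general fibre, of dimension $g\leq j$. Every divisor on the total space restricts on $G$ to a rational multiple of $-K_G$, up to $\Q$-linear equivalence. The multiple is non-negative for pseudoeffective divisors and positive for big ones. Since $\Gamma'-\Gamma''$ is ample on $G$, some component $E$ of $\Gamma'$ is ample on $G$. It has coefficient $1$ in $\Lambda$.

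Discard the other components of $\Lambda$. We obtain a dlt pair
$$
(G,\ E+H_1+\dots+H_b+\lambda H)
$$
whose log canonical divisor is anti-ample. Each of $E,H_1,\dots,H_b$ is normal, on the total space and hence on $G$: for $j\geq2$ they are prime components of the reduced boundary of a dlt pair, and for $j=1$ they are sets of points. So Lemma \ref{lem:cone} applies.

It gives $j\geq g>b$, whence $b=c-1$. As $K_{\widetilde F}+cL$ is pseudoeffective and $E$ is ample on $G$, the divisor $K_G+E+H_1+\dots+H_b+H$ is ample. The lemma now gives $\lambda\leq t_{g-b}\leq t_{j-b}$, against the choice of $\lambda$.
\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof2}

We need two known facts about a foliation $\F$, with $0\neq\F\subsetneq T_Y$, on a normal projective variety $Y$.
\begin{enumerate}
\item[(F1)] If all Harder--Narasimhan slopes of $\F$ with respect to an ample class are positive, then the general leaf is algebraic \cite{BM,KST}.
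\item[(F2)] Suppose that the general leaf is algebraic and that $-K_\F=c_1(\F)$ is $\Q$-Cartier and ample. Let $F$ be the normalization of the closure of a general leaf. Then there is an effective $\Q$-divisor $\Delta$ with $K_F+\Delta\sim_\Q K_{\F|F}$ such that $(F,\Delta)$ is not klt (see \cite[Prop.~5.8]{AD1} and \cite[\S3]{AD2}).
\end{enumerate}

Take a minimal negative fibration of $V$, and let $\Y\to Z$, $M$ and $m$ be as in Proposition \ref{prop:mori}. Put $e=m-c$, so that $\dim Z=k-e$. It only remains to bound the degree of the fibres. If $e=0$ this degree is $1$, so we assume $e\geq1$.

Let $\mathbb K=\C(Z)$ and let $Y$ be the geometric generic fibre of $\Y\to Z$. We identify the algebraic closure of $\mathbb K$ with $\C$ and regard $Y$ as a complex klt Fano variety. Its class group is finitely generated. The Weil divisors on $Y$ defined over $\mathbb K$ are $\Q$-Cartier and numerically proportional. Hence, modulo numerical equivalence, they form an infinite cyclic group. Let $A$ be an ample generator and write
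$$
M\equiv qA,\qquad-K_Y\equiv aA.
$$
The integers $q$ and $a$ are positive, and since $-(K_Y+cM)$ is ample,
\begin{equation}\label{eq:index}
a\geq cq+1.
\end{equation}
Let $\pi:\widetilde Y\to Y$ be a resolution on which $L$ is defined. By the negativity lemma $\pi^*M\sim_\Q L+N$ with $N$ effective. So the degree of the fibres is
\begin{equation}\label{eq:deg}
L^m\leq M^m=q^mA^m.
\end{equation}

\begin{lemma}\label{lem:fol}
Let $\F$ be a foliation on $Y$, defined over $\mathbb K$, of rank $0<j<m$, all of whose Harder--Narasimhan slopes are positive. Then $\deg\F\leq q\theta_j$.
\end{lemma}

\begin{proof}
By (F1) the leaves are algebraic. As $\F$ is defined over $\mathbb K$, they give a fibration of $V$ with fibres of dimension $j<m$. By minimality it is not negative, so $K+cL$ is pseudoeffective on a resolution of a very general leaf. We have $-K_\F\equiv\sigma M$ with $\sigma=(\deg\F)/q>0$. By (F2) and the relation $\pi^*M\sim_\Q L+N$, Proposition \ref{prop:leaf} applies to that leaf and gives $\sigma\leq\theta_j$.
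\end{proof}

Let $\nu_1\geq\dots\geq\nu_{m+1}$ be the weights of $(Y,A)$. Their sum is $a$. We compare them with the positive numbers
$$
\beta_i=q(\theta_i-\theta_{i-1})\quad(1\leq i\leq m-1),\qquad\beta_m=q(c-\theta_{m-1}),\qquad\beta_{m+1}=1.
$$

\begin{lemma}\label{lem:tails}
All the weights are positive. If $j=0$ or $\nu_j>\nu_{j+1}$, then
\begin{equation}\label{eq:tails}
\sum_{i>j}\nu_i\geq\sum_{i>j}\beta_i.
\end{equation}
\end{lemma}

\begin{proof}
The right hand side is $q(c-\theta_j)+1$ for $j<m$, and $1$ for $j=m$. For $j=0$ the inequality is \eqref{eq:index}, and it gives $\nu_1>0$. It is enough to prove \eqref{eq:tails} when $\nu_j>\nu_{j+1}$ and $\nu_j>0$. Indeed it then implies $\nu_{j+1}>0$, and we can go on to the next step of the filtration.

Let $\E\subset\D$ be the term of rank $j$ of the Harder--Narasimhan filtration. By uniqueness it is defined over $\mathbb K$. The left hand side of \eqref{eq:tails} is $a-\deg\E$. The bracket of vector fields on $P$ induces an $\O$-linear map $\bigwedge^2\E\to\D/\E$, which vanishes because $2\nu_j>\nu_{j+1}$. So the saturation $\F$ of the image of $\E$ in $T_Y$ is a foliation. By \eqref{eq:atiyah} it has rank $j$ or $j-1$, and $\deg\F\geq\deg\E>0$. In particular $\F\neq0$. All its slopes are at least $\nu_j$.

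If $\F\neq T_Y$, then \eqref{eq:tails} follows from Lemma \ref{lem:fol} and \eqref{eq:index}, since the $\theta_i$ increase and are less than $c$.

If $\F=T_Y$, then $j=m$, and the map $\O\to\D/\E$ is a non-zero section of a sheaf of rank one. This section vanishes on a divisor. Otherwise \eqref{eq:atiyah} would split off a subset of codimension two, and $\O(A)$ would have a connection on a general complete intersection curve, where it has positive degree. So the integer $a-\deg\E$ is at least $1$, as required.
\end{proof}

We can now conclude. With the convention $1/\nu_0=0$, summation by parts and Lemma \ref{lem:tails} give
$$
\sum_{i=1}^{m+1}\frac{\nu_i-\beta_i}{\nu_i}=\sum_{j=0}^{m}\Big(\frac1{\nu_{j+1}}-\frac1{\nu_j}\Big)\sum_{i>j}(\nu_i-\beta_i)\geq0.
$$
Thus the arithmetic mean of the ratios $\beta_i/\nu_i$ is at most $1$. Hence
\begin{equation}\label{eq:amgm}
\beta_1\cdots\beta_{m+1}\leq\nu_1\cdots\nu_{m+1},
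\end{equation}
with equality only if $\nu_i=\beta_i$ for all $i$. By \eqref{eq:deg} and Theorem \ref{thm:weights},
\begin{equation}\label{eq:chain}
L^m\leq q^mA^m\leq\frac{q^m}{\nu_1\cdots\nu_{m+1}}\leq\frac{q^m}{\beta_1\cdots\beta_{m+1}}=\frac1{(t_1-t_0)\cdots(t_e-t_{e-1})(1-t_e)}.
\end{equation}
For the values \eqref{eq:syl} the last term is $s_1\cdots s_e(s_{e+1}-1)=(s_{e+1}-1)^2$. This proves Theorem \ref{thm:main2}.\qed

\section{Proof of Theorem \ref{thm:main3}}\label{sec:proof3}

\subsection{The examples}
We prove (a). All weights of $\p_{n,k}$ divide $u$, and their sum is $cu+1$. So $\O(u)$ is an ample and globally generated line bundle, and the intersection of $c$ general members of $|\O(u)|$ is a klt Fano variety. The degree of $\O(u)$ is $u\,s_1\cdots s_k=u^2$.

Let $x_1,\dots,x_n$ be the coordinates on the affine space where the first homogeneous coordinate equals $1$, and let $w_1,\dots,w_n$ be their weights, so that $\sum w_i=cu$. The sections of $\O(u)$ are the polynomials in the $x_i$ of weighted degree at most $u$. They include $1,x_1,\dots,x_n$, so $|\O(u)|$ is birational to its image.

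Let $F$ be a subvariety of dimension $0<j<n$ meeting this affine space, and let $\widetilde F$ be a resolution. Choose a set $J$ of $j$ indices such that the form
$$
\omega=\bigwedge_{i\in J}dx_i=\Big(\prod_{i\in J}x_i\Big)\bigwedge_{i\in J}\frac{dx_i}{x_i}
$$
is non-zero on $\widetilde F$. Let $L_0\in|L|$ be the divisor of the section $1$, and let $E$ be a prime divisor of $\widetilde F$ with multiplicity $h$ in $L_0$. Since $x_i^{u/w_i}$ is a section of $\O(u)$, we have $\operatorname{ord}_Ex_i\geq-hw_i/u$. If $h=0$, then $\omega$ is regular along $E$. If $h>0$, then
$$
\operatorname{ord}_E\omega\geq-1-\frac hu\sum_{i\in J}w_i>-1-ch.
$$
So $\omega$ is a non-zero section of $K_{\widetilde F}+cL$. If $j=c$, it follows that $F$ does not map to a linear space. If $j>c$, its section by $c$ general hyperplanes has positive geometric genus. Thus $F$ cannot be a fibre as in Theorem \ref{thm:main2}.

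\subsection{The case of equality}
We prove (b), keeping the notation of \S\ref{sec:proof2}. By assumption the minimal negative fibration is constant, so $m=n$ and $Y$ is birational to $V$. All the inequalities in \eqref{eq:chain} are equalities. By \eqref{eq:amgm},
\begin{equation}\label{eq:weights}
(\nu_1,\dots,\nu_{n+1})=\Big(\underbrace{q,\dots,q}_{c-1},\frac q{s_1},\dots,\frac q{s_k},\frac qu,1\Big).
\end{equation}
Since $k\geq2$, each of the weights $q/s_1,\dots,q/s_k$ occurs exactly once.

A non-zero torsion class in $\Cl(Y)$ would give a cover $Y'\to Y$ of degree larger than one, \'etale in codimension one. The pull-back of $A$ would have the same weights and larger degree, against Theorem \ref{thm:weights}(a). So $\Cl(Y)=\Z A$. Hence $M\sim qA$, and $R$ is the Cox ring of $Y$, which is factorial.

We now split off variables one at a time. Suppose that $R=R'[x_1,\dots,x_j]$ is a polynomial ring over a graded subalgebra $R'$, with $j\geq0$ and $\deg x_i=\nu_i$. Put $\nu=\nu_{j+1}$, and suppose that $\nu=q$ or that $\nu$ occurs only once in \eqref{eq:weights}. We claim that $R'=R''[x_{j+1}]$, with $\deg x_{j+1}=\nu$.

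The derivations $\partial/\partial x_i$ give a splitting
$$
\D=\O(\nu_1A)\oplus\dots\oplus\O(\nu_jA)\oplus\G,
$$
where $\G$ consists of the vector fields killing $x_1,\dots,x_j$. The maximal destabilizing subsheaf $\G_1$ of $\G$ has slope $\nu$. If it has rank one, it is isomorphic to $\O(\nu A)$. If $\nu=q$, then differentiating the elements of $R_q$ defines a map
$$
\G_1(-qA)\longrightarrow R_q^\vee\otimes\O.
$$
It is injective, because $|M|$ is birational to its image. A reflexive subsheaf of degree zero of a trivial sheaf is trivial, so $\G_1$ is a sum of copies of $\O(qA)$.

In both cases we obtain a non-zero map $\partial:\O(\nu A)\to\G$. The commutator $[\partial/\partial x_i,\partial]$ is a map $\O((\nu+\nu_i)A)\to\G$, so it vanishes. Thus $\partial$ preserves $R'$. By Theorem \ref{thm:weights}(b) there is an $x\in R_\nu$ with $\partial x=1$. Setting $x_1=\dots=x_j=0$ in $x$, we get $x_{j+1}\in R'_\nu$ with $\partial x_{j+1}=1$. Since $\partial$ has negative degree, it is locally nilpotent, and so $R'=R''[x_{j+1}]$ with $R''=R'\cap\ker\partial$. This proves the claim.

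If $\nu_n>1$, the claim applies $n+1$ times, and $R$ is a polynomial ring with weights \eqref{eq:weights}. All of them but the last are multiples of $\nu_n$. Since $\mathbb G_m$ acts freely on $P$, the function $x_{n+1}$ has no zeros on $P$. It is then a unit of $R$, which is absurd. Hence $\nu_n=1$ and $q=u$.

The claim still applies $n-1$ times, and gives $R=R'[x_1,\dots,x_{n-1}]$ with $R'$ factorial of dimension two. By the equality in Theorem \ref{thm:weights}(a), the Hilbert series of $R'$ is asymptotic to $(1-z)^{-2}$ as $z\to1^-$. The quotients of homogeneous elements of $R'$ of equal degree form the function field of a curve. This curve is dominated by $Y$, so it is rational. Write its function field as $\C(y_0/y_1)$, with $y_0,y_1\in R'_d$ coprime.

Each non-zero $R'_p$ has the form $g\Phi$, where $\Phi$ is a space of binary forms in $y_0,y_1$ of some degree $h$, without common factors, and $g$ lies in the fraction field of $R'$. Coprime binary forms stay coprime in $R'$, so $g\in R'$ and $hd\leq p$. Thus $\dim R'_p\leq p/d+1$. The Hilbert series forces $d=1$, and then $R'=\C[y_0,y_1]$.

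We have shown that $Y=\p_{n,k}$ and $M=\O(u)$. Finally $L^n=M^n$ and $M$ is an ample Cartier divisor, so the subsystem of $|M|$ which defines $Y\dashrightarrow V$ has no base points. Hence $Y\to V$ is a finite birational morphism, that is, the normalization of $V$.\qed

\end{document}
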